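\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\les}{\lesssim}
\newcommand{\wkly}{\rightharpoonup}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defn}{Definition}
\newtheorem{remark}{Remark}

\title{Modified scattering and the uniform-in-time semiclassical limit\\ for fermions with Coulomb interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Hartree equation with Coulomb interaction describes a gas of fermions in the mean-field regime, and it reduces to the Vlasov-Poisson system as $\hbar\to0$. We prove that this limit holds uniformly for all times, and commutes with modified scattering, whenever the classical field decays at its natural rate $t^{-2}$. This covers small data for either sign of the interaction and, in the repulsive case, spherically symmetric classical data of any size. We also obtain the optimal decay of the quantum density and field with constants independent of $\hbar$. No semiclassical regularity is assumed, so the quantum data may be Slater determinants and the classical data may be discontinuous. Nevertheless, strong $L^2$ convergence of the initial Wigner transforms persists in the modified free frame up to and including $t=\infty$.
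\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The Hartree equation and its classical limit}

We study the long-time behavior of a gas of fermions in $\R^3$ in the semiclassical mean-field regime. Let $\hbar\in(0,1]$, $h=2\pi\hbar$ and $p=-i\hbar\nabla$. The state of the gas is a nonnegative trace class operator $\gamma(t)$ on $L^2(\R^3)$ which solves the Hartree equation
\begin{equation}\label{H}
i\hbar\p_t\gamma=\big[\tfrac12|p|^2+V*\rho,\gamma\big],\qquad \rho(t,x)=h^3\gamma(t;x,x),\qquad V(x)=\frac{\lambda}{4\pi|x|}.
\end{equation}
The interaction is repulsive for $\lambda=1$ and attractive for $\lambda=-1$. At zero temperature $\gamma$ is a projection of rank about $h^{-3}$, which corresponds to a Slater determinant. As $\hbar\to0$, the Wigner transform
$$W[\gamma](x,v)=\int\gamma\big(x+\tfrac y2,x-\tfrac y2\big)e^{-iv\cdot y/\hbar}dy$$
formally converges to a solution of the Vlasov-Poisson system
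\begin{equation}\label{VP}
\p_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad \rho=\int f\,dv.
\end{equation}
For both equations we write $E=-\nabla V*\rho$. Since they are autonomous, we may prescribe the data $\gamma_1$, $f_1$ at time $t=1$.

Dispersing solutions of either equation do not approach free solutions, because the Coulomb force has long range. They scatter only after a logarithmic correction. The question addressed here is whether the limits $t\to\infty$ and $\hbar\to0$ commute. Each has been studied extensively on its own.

\medskip
\textbf{a. The limit $t\to\infty$.} For \eqref{H} with $\hbar=1$ and small data of rank one, modified scattering is due to Hayashi and Naumkin \cite{HN}; see also \cite{KP,PX}. Operators of infinite rank were treated by Nguyen and You \cite{NY}, the exchange term was included in \cite{KLYY}, and Xie \cite{Xie} obtained $L^2$ asymptotics for large repulsive data of rank one. These results concern a fixed value of $\hbar$. For \eqref{VP}, the decay of small solutions goes back to Bardos and Degond \cite{BD}, and modified scattering was proved in \cite{CK,IPWW,FOPW,Pan}. Large spherically symmetric plasmas \cite{Horst} and their perturbations \cite{Big} behave in the same way. Recently, Cavanagh \cite{Cav} proved modified scattering for the Vlasov-Hartree system without using any derivative of the classical distribution. His method is our starting point.

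\medskip
\textbf{b. The limit $\hbar\to0$.} Weak convergence on bounded time intervals was established by Lions and Paul \cite{LPaul} and by Markowich and Mauser \cite{MM}. Rates were obtained in \cite{GP,Laf1,LS,IL}, with constants that grow in time. Estimates which are uniform in both $t$ and $\hbar$ are more recent. Lafleche \cite{Laf2} proved them for concentrated data and short-range interactions, which may have a Coulomb singularity. Hadama and Hong \cite{HH} proved uniform decay and the weak convergence of scattering states for small data and short-range potentials, including $|x|^{-\alpha}$ with $1<\alpha<5/3$. Hadama \cite{Had} obtained uniform decay for small data and long-range interactions that are smooth. To our knowledge, for the Coulomb potential itself, both the uniform decay and the convergence of scattering states have remained open.

\subsection{Main results}

Fix $a\in(\frac32,2)$ and let $\Lambda=(1+|x|^2+|p|^2)^{1/2}$. We measure a nonnegative operator by
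$$\|\gamma\|_{\cX}:=\|\Lambda^a\gamma\Lambda^a\|_{\mathrm{op}}+h^3\Tr(\Lambda\gamma\Lambda).$$
The classical counterpart of this quantity is $\|\jb{(x,v)}^{2a}f\|_{L^\infty}+\|\jb{(x,v)}^2f\|_{L^1}$, which involves no derivative of $f$. Solutions always have locally bounded density; see Definition \ref{def}. Our first result gives the optimal decay uniformly in $\hbar$.

\begin{thm}[Uniform decay]\label{decay}
There is $\eps_0>0$, depending only on $a$, with the following property. If $\hbar\in(0,1]$, $\lambda=\pm1$, $\gamma_1\geq0$ and $\eps:=\|\gamma_1\|_{\cX}\leq\eps_0$, then \eqref{H} has a unique global solution, and
$$\|\rho(t)\|_{L^\infty}\les\eps t^{-3},\qquad\|E(t)\|_{L^\infty}\les\eps t^{-2},$$
with constants independent of $\hbar$.
\end{thm}

The second result describes every solution with this decay, small or not. Let $\mathcal T$ be the space of Schwartz functions on $\R^6$ whose Fourier transform in the second variable belongs to $C_c^\infty(\R^6)$. It is dense in $L^2$. The exponent $c>0$ below depends only on $a$.

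\begin{thm}[Modified scattering]\label{modscat}
Let $\gamma$ be a global solution of \eqref{H} with $\|\gamma_1\|_{\cX}+\sup_tt^3\|\rho(t)\|_{L^\infty}\leq A$. There is a trace class operator $\gamma_\infty\geq0$, with the same nonzero eigenvalues and multiplicities as $\gamma_1$, such that the following holds. Put $m_\infty(q)=h^3\gamma_\infty(q,q)$, $U_\infty=V*m_\infty$, and
$$(\mathcal D_tu)(x)=t^{-3/2}\exp\Big(\frac i\hbar\Big[\frac{|x|^2}{2t}-\ln(t)U_\infty\big(\tfrac xt\big)\Big]\Big)u\big(\tfrac xt\big),\qquad\gamma^\sharp(t)=\mathcal D_t^*\gamma(t)\mathcal D_t.$$

(i) (Strong asymptotics) As $t\to\infty$, $\Tr|\gamma^\sharp(t)-\gamma_\infty|\to0$ and $t^3\rho(t,t\,\cdot)\to m_\infty$ in $L^1$.

(ii) (Uniform rates) For $\varphi\in\mathcal T$, with constants independent of $\hbar$,
\begin{gather}
\|t^2E(t,t\,\cdot)+\nabla U_\infty\|_{L^\infty}\les_At^{-c},\label{Erate}\\
\big|\jb{W[\gamma^\sharp(t)]-W[\gamma_\infty],\varphi}\big|\les_{A,\varphi}t^{-c}.\label{weakrate}
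\end{gather}
\end{thm}

Our main result is that dispersion passes from the classical solution to the quantum ones, and that the two limits then commute. It has no smallness assumption. We write $\gamma^\sharp(\infty)=\gamma_\infty$, and $d_W$ for the quadratic Wasserstein distance.

\begin{thm}[Semiclassical limit for all times]\label{limit}
Let $\hbar_n\to0$, and let $\gamma_1^n\geq0$ satisfy $\sup_n\|\gamma_1^n\|_{\cX}<\infty$ and $W[\gamma_1^n]\wkly f_1$ in $L^2(\R^6)$. Suppose that \eqref{VP} has a global solution $f$ with datum $f_1$ such that
\begin{equation}\label{D}
\sup_{t\geq1}t^2\|E(t)\|_{L^\infty}<\infty.
\end{equation}

(i) (Classical profile) There is $f_\infty\in L^1\cap L^\infty$ such that, with $U_\infty=V*\int f_\infty(\cdot,\xi)d\xi$ and
$$\mathcal M_t(q,\xi)=\Big(tq,\ q+\frac{\xi-\ln(t)\nabla U_\infty(q)}t\Big),$$
the function $f^\sharp(t):=f(t)\circ\mathcal M_t$ converges to $f^\sharp(\infty):=f_\infty$ in $L^1\cap L^2$.

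(ii) (Convergence) For large $n$, \eqref{H} has a global solution $\gamma^n$ with datum $\gamma_1^n$, and $t^3\|\rho^n(t)\|_{L^\infty}$ is bounded uniformly in $t$ and $n$. Moreover, for every $\varphi\in L^2$,
\begin{equation}\label{weaklimit}
\sup_{t\geq1}t^2\|E^n(t)-E(t)\|_{L^\infty}\to0,\qquad\sup_{1\leq t\leq\infty}\big|\jb{W[\gamma^{n\sharp}(t)]-f^\sharp(t),\varphi}\big|\to0.
\end{equation}
If $W[\gamma_1^n]\to f_1$ strongly in $L^2$, then
\begin{equation}\label{stronglimit}
\sup_{1\leq t\leq\infty}\big\|W[\gamma^{n\sharp}(t)]-f^\sharp(t)\big\|_{L^2}\to0.
\end{equation}

(iii) (Rate) Let $n$ be large and $0<\delta\leq\frac13$. Suppose there is a measurable family of operators $S(z)\geq0$, $z=(x_z,v_z)\in\R^6$, with $h_n^3\Tr S(z)=f_1(z)$, $\int S(z)dz=\gamma_1^n$, and
$$h_n^3\int\Tr\big((|x-x_z|^2+|p-v_z|^2)S(z)\big)dz\leq\delta^2.$$
Then, with constants independent of $n$ and $\delta$,
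\begin{equation}\label{rate}
\sup_{t\geq1}t^{-1}d_W\big(\rho^n(t),\rho(t)\big)\les\delta\exp\big(C\sqrt{\ln(1/\delta)}\big).
\end{equation}
\end{thm}

\begin{cor}\label{cases}
A global solution satisfying \eqref{D} exists, so that the conclusions of Theorem \ref{limit} hold, in each of the following cases:

(a) $\lambda=\pm1$ and $\sup_n\|\gamma_1^n\|_{\cX}\leq\eps_0$;

(b) $\lambda=1$, and $f_1$ is compactly supported and spherically symmetric, of any size.
\end{cor}

On bounded time intervals the proof gives uniform bounds for arbitrary large data.

\begin{cor}\label{finite}
For all $A,T$ there are $\hbar_0,C>0$ such that, if $\lambda=\pm1$, $\hbar\leq\hbar_0$, $\gamma_1\geq0$ and $\|\gamma_1\|_{\cX}+h^3\Tr(|p|^7\gamma_1)\leq A$, then \eqref{H} has a solution on $[1,T]$ with $\|\rho(t)\|_{L^\infty}\leq C$.
\end{cor}

\begin{remark}
In case (b) the quantum data need not be symmetric. A basic example is a Fermi sea released from a harmonic trap, $\gamma_1=\mathbf 1(|x|^2+|p|^2\leq\mu)$, with any $\mu>0$. These projections are bounded in $\cX$. By Weyl's law their Wigner transforms converge weakly to the indicator function of a ball, and $\|W[\gamma_1]\|_{L^2}^2=h^3\Tr\gamma_1$ converges to its volume. Hence \eqref{stronglimit} applies, and each $\gamma_\infty^n$ is again a projection. In case (a), a datum $\eps\Pi$ describes a projection $\Pi$ with coupling constant $\eps\lambda$.
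\end{remark}

\begin{remark}
The family $S$ in (iii) is a coupling in the sense of Golse and Paul \cite{GP}. For the anti-Wick quantization of $f_1$ one can take $\delta^2=3\hbar\|f_1\|_{L^1}$, and \eqref{rate} gives the rate $\hbar^{1/2-o(1)}$. The factor $t^{-1}$ measures distances relative to the size of the expanding cloud.
\end{remark}

\begin{remark}
For general large repulsive data, \eqref{D} is a well-known open problem about \eqref{VP}, and we do not prove it. Note also that \eqref{stronglimit} compares each solution in its own modified frame.
\end{remark}

\subsection{Difficulties and sketch of the proof}

\textbf{a. The quantum part.} In the variable $q=x/t$, the Hamiltonian becomes $|p|^2/2t^2+U/t$, where $U=V*m$ and $m(t,q)=t^3\rho(t,tq)$. The optimal decay of $\rho$ is the boundedness of $m$. This would follow from a bound on the operator $\jb p^a\gamma\jb p^a$ in the new variables, because $2a>3$. There are two obstacles. First, the force $\nabla U/t$ makes momenta grow logarithmically. Second, projections have no regularity which is uniform in $\hbar$ at the level of operator norms, so we can only expect $m\in L^\infty$, and then $\nabla U$ is not even Lipschitz.

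The growth is usually removed by the phase $\int U\,dt/t$, as in \cite{HN,GV}; see \cite{Hua} for a kinetic version. Here that phase is too rough to be differentiated. Following H\"ormander's idea of regularizing a long-range potential at a time-dependent scale \cite{Hor}, we put into the phase only the part of $U$ at scales above $t^{-1/4}$. Its derivatives are paid for by the factor $t^{-2}$ in the kinetic energy. The rest of $U$ is small in $C^{1,b}$, and this is enough to commute it with $\jb p^a$ precisely because $a<2$. The use of a weight of order between $3/2$ and $2$, together with H\"older bounds for the Coulomb field, comes from the bosonic estimates of \cite{Cav}. We give a version whose constants do not depend on $\hbar$.

\medskip
\textbf{b. The passage to the limit.} Three further ideas of \cite{Cav} replace the missing regularity. First, the rescaled density $m$ converges weakly with a rate, and the Coulomb kernel turns this into strong convergence of $U$; see also \cite{IPWW}. We show that the rate is uniform in $\hbar$. Consequently, a quantum solution which follows the classical one up to a large fixed time can never leave it afterwards, and this is how we reach large data. Second, the classical flow converges in the modified frame if the argument of the logarithmic correction is frozen. Our field is only log-Lipschitz, so the $C^1$ convergence used in \cite{Cav} is unavailable, and we prove injectivity of the limit by an Osgood argument. Third, weak convergence becomes strong when the $L^2$ norm is conserved. We apply this to the joint limit in $t$ and $\hbar$.

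\subsection{Key contributions}

\textbf{a. The Coulomb potential.} Theorem \ref{decay} treats the singularity and the long range of $V$ together, without logarithmic loss. The works \cite{Laf2,HH} allow the former and \cite{Had} allows the latter.

\medskip
\textbf{b. Large, zero-temperature data.} Theorem \ref{limit} gives convergence for all times and convergence of scattering states, in a strong topology, for data which are neither small nor regular.

\subsection{Future questions}

\textbf{a. Exchange.} The exchange term of the Hartree-Fock equation has long range too, but it is not a multiplication operator and our phase does not remove it. It would be interesting to make the results of \cite{KLYY} uniform in $\hbar$.

\medskip
\textbf{b. Strong rates.} We obtain no rate in \eqref{stronglimit}. One may hope for a power of $\hbar$ when $f_1$ is the indicator function of a smooth set.

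\subsection{Plan of the paper}

Section \ref{prelim} introduces the rescaled equations and the potential estimates. Section \ref{quantum} contains the weighted propagation estimate and the proof of Theorem \ref{decay}. The classical flow is studied in Section \ref{classical}. The remaining results are proved in Section \ref{asymp}.

\section{Preliminaries}\label{prelim}

\subsection{Notation}
\begin{itemize}
\item We fix exponents $a-1<b<\beta<1$. The letter $c$ denotes a positive exponent depending only on these, which may decrease from line to line. Implicit constants never depend on $\hbar$ unless indicated.
\item We write $\jb x=(1+|x|^2)^{1/2}$, $\|G\|_{C^\beta}=\|G\|_{L^\infty}+[G]_\beta$ with $[G]_\beta$ the H\"older seminorm, and $\|U\|_{C^{1,\beta}}=\|U\|_{L^\infty}+\|\nabla U\|_{C^\beta}$. Unlabeled norms are $L^2$ norms or operator norms.
\item $\eta_r$ is a standard mollifier at scale $r$, and $\omega(r)=r\ln(e+1/r)$.
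\item The density of an operator $\Gamma$ is $h^3\Gamma(q,q)$.
\end{itemize}

\subsection{Potential estimates}

We use the standard bounds
\begin{equation}\label{pot}
\|V*u\|_{L^\infty}\les\|u\|_{L^1\cap L^2},\qquad\|V*u\|_{C^{1,\alpha}}\les_\alpha\|u\|_{L^1\cap L^{3/(1-\alpha)}}\quad(0<\alpha<1),
\end{equation}
and
\begin{equation}\label{loglip}
|\nabla V*u(q)-\nabla V*u(q')|\les\|u\|_{L^1\cap L^\infty}\,\omega(|q-q'|).
\end{equation}
The next lemma will be applied to both the classical and the quantum densities.

\begin{lem}\label{cauchy}
Suppose that $\p_tm+t^{-2}\dv j=0$ on $[1,T]$ and
$$\|m(t)\|_{L^1\cap L^\infty}+\|j(t)\|_{L^1}\leq K(1+\ln t)^3.$$
Then $U=V*m$ satisfies, for $1\leq s\leq t\leq T$,
$$\|U(t)-U(s)\|_{C^{1,\beta}}\les K\min\big(s^{-c},(t-s)^c\big).$$
\end{lem}

\begin{proof}
Let $s<t\leq2s$. Put $\kappa=(t-s)/s^2\leq\min(1/s,t-s)$ and $K_s=K(1+\ln s)^3$. Then $m(t)-m(s)=\dv J$ with $\|J\|_{L^1}\les K_s\kappa$. Let $u=U(t)-U(s)$ and $\beta'=(1+\beta)/2$. For $r\leq1$, \eqref{pot} gives $\|u-\eta_r*u\|_{C^{1,\beta}}\les K_sr^{\beta'-\beta}$. The derivatives of $\eta_r*V$ of order at most three are $O(r^{-4})$, so $\|\eta_r*u\|_{C^2}\les K_sr^{-4}\kappa$. Taking $r=\kappa^{1/5}$ and $c=(\beta'-\beta)/10$, we find
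$$\|u\|_{C^{1,\beta}}\les K_s\kappa^{2c}\les K\kappa^c.$$
The case $t>2s$ follows by summing over dyadic intervals.
\end{proof}

\subsection{Solutions and self-similar variables}

\begin{defn}\label{def}
A solution of \eqref{H} is a family $\gamma(t)$ obtained by conjugating $\gamma_1$ with the unitary propagator of $\frac12|p|^2+V*\rho(t)$, where $\rho$ is the density of $\gamma$. A solution of \eqref{VP} is a nonnegative, weakly continuous distributional solution in $L^\infty_{\mathrm{loc}}(L^1\cap L^\infty)$. In both cases we require $\rho\in C_tL^1\cap L^\infty_{\mathrm{loc}}L^\infty$.
\end{defn}

We need the following known facts about \eqref{VP}, valid for both signs of $\lambda$.
\begin{itemize}
\item[(F1)] A distributional solution in $L^\infty([1,T];L^1\cap L^\infty)$ with bounded density is determined by its datum \cite{Loe,Miot}. It is constant along the characteristic flow \cite{DL}, which consists of measure-preserving homeomorphisms by \eqref{loglip}.
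\item[(F2)] If $0\leq f_1\les\jb v^{-2a}$ and $\iint\jb v^7f_1<\infty$, there is a global solution with locally bounded density \cite{LP}.
\item[(F3)] If $m,m'\geq0$ have equal mass, finite second moments, and are bounded by $R$, then $\|\nabla V*(m-m')\|_{L^2}\leq R^{1/2}d_W(m,m')$ \cite{Loe}.
\end{itemize}

For either equation, set
$$m(t,q)=t^3\rho(t,tq),\qquad U=V*m,\qquad\text{so that}\quad t^2E(t,tq)=-\nabla U(t,q).$$
On the quantum side, let $(\mathcal L_tw)(x)=t^{-3/2}e^{i|x|^2/2\hbar t}w(x/t)$ and $\Gamma(t)=\mathcal L_t^*\gamma(t)\mathcal L_t$. The density of $\Gamma$ is $m$, and \eqref{H} becomes
\begin{equation}\label{lensH}
\Gamma(t)=\cU(t)\Gamma(1)\cU(t)^*,\qquad i\hbar\p_t\cU=\Big(\frac{|p|^2}{2t^2}+\frac{U}t\Big)\cU,\qquad\cU(1)=I,
\end{equation}
where now $p=-i\hbar\nabla_q$. On the classical side, as in \cite{FOPW}, $g(t,q,\xi)=f(t,tq,q+\xi/t)$ has density $m=\int g\,d\xi$ and solves
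\begin{equation}\label{lensVP}
\p_tg+t^{-2}\xi\cdot\nabla_qg-t^{-1}\nabla U\cdot\nabla_\xi g=0.
\end{equation}
The two changes of variables agree: $W[\Gamma(t)](q,\xi)=W[\gamma(t)](tq,q+\xi/t)$.

\subsection{Densities and Wigner transforms}

\begin{lem}\label{weights}
(i) If $\Gamma\geq0$ and $\|\jb p^a\Gamma\jb p^a\|\leq A$, then $\Gamma\leq A\jb p^{-2a}$, and the density of $\Gamma$ is at most $CA$.

(ii) We have
$$\|\jb p^a\gamma_1\jb p^a\|+\|\jb p^a\Gamma(1)\jb p^a\|+h^3\Tr\big((1+|q|^2+|p|^2)\Gamma(1)\big)\les\|\gamma_1\|_{\cX}.$$
\end{lem}

\begin{proof}
The operator inequality in (i) is immediate. For real $\psi\in C_c^\infty$ it gives
$$h^3\Tr(\psi\Gamma\psi)\leq Ah^3\Tr(\psi\jb p^{-2a}\psi)=A\|\psi\|^2\int\jb\xi^{-2a}d\xi,$$
and the integral is finite because $2a>3$.

For (ii), note that $\mathcal L_1^*(p-x)\mathcal L_1=p$. Let $(X,P)$ be either $(x,p)$ or $2^{-1/2}(p+x,p-x)$. Both pairs satisfy the canonical commutation relations, and $|X|^2+|P|^2=\Lambda^2-1$. This gives the trace bound. Also,
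$$|P|^2|X|^2+|X|^2|P|^2=2\sum_jP_j|X|^2P_j-6\hbar^2\geq-6,$$
so $\jb P^4\les\Lambda^4$. The L\"owner-Heinz inequality yields $\jb P^{2a}\les\Lambda^{2a}$, and the operator bounds follow.
\end{proof}

Write $\Gamma=\sum\nu_j|w_j\rangle\langle w_j|$, and let $M=h^3\Tr\Gamma$ and $\mathcal K=h^3\Tr(|p|^2\Gamma)$. We will work with
$$k(q,y)=h^3\sum_j\nu_jw_j\big(q+\tfrac{\hbar y}2\big)\overline{w_j\big(q-\tfrac{\hbar y}2\big)}=\int W[\Gamma](q,\xi)e^{i\xi\cdot y}d\xi.$$
Thus $k(\cdot,0)=m$, and $\jb{W[\Gamma],\varphi}=\iint k\chi$ for $\varphi\in\mathcal T$, where $\chi\in C_c^\infty$ is a partial Fourier transform of $\varphi$. By Cauchy-Schwarz and Plancherel,
\begin{equation}\label{kbounds}
\|k(\cdot,y)\|_{L^1}\leq M,\qquad\|\nabla_yk(\cdot,y)\|_{L^1}\les(M\mathcal K)^{1/2},\qquad\|W[\Gamma]\|_{L^2}^2=h^3\Tr\Gamma^2\leq M\|\Gamma\|.
\end{equation}
Put $D_\hbar U(q,y)=\hbar^{-1}\big(U(q+\frac{\hbar y}2)-U(q-\frac{\hbar y}2)\big)$, so that $|D_\hbar U|\leq|y|\|\nabla U\|_{L^\infty}$. Conjugating $\Gamma$ by $e^{i\theta/\hbar}$ multiplies $k$ by $e^{iD_\hbar\theta}$. Equation \eqref{lensH} gives, in distributions,
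\begin{equation}\label{keq}
\p_tk=\frac i{t^2}\nabla_q\cdot\nabla_yk-\frac it(D_\hbar U)k,\qquad\p_tm+t^{-2}\dv j=0,\quad j=-i\nabla_yk(\cdot,0).
\end{equation}
With $y\cdot\nabla U$ in place of $D_\hbar U$, the first equation is the Fourier transform of \eqref{lensVP}.

Finally, recall that the convolution of $W[\Gamma]$ with $(\pi\hbar)^{-3}e^{-|z|^2/\hbar}$ is the expectation of $\Gamma$ in a coherent state \cite{LPaul}. It lies between $0$ and $\|\Gamma\|$, has integral $M$, and has the same weak limits as $W[\Gamma]$ when $\hbar\to0$. Hence such limits are nonnegative, bounded and integrable, and they inherit bounds on moments. If $\Gamma\leq A\jb p^{-2a}$, they are at most $A\jb\xi^{-2a}$. In particular, by Lemma \ref{weights}, the datum in Theorem \ref{limit} satisfies
\begin{equation}\label{g1}
0\leq f_1\les\jb v^{-2a},\qquad g(1)\les\jb\xi^{-2a},\qquad\iint(1+|q|^2+|\xi|^2)g(1)<\infty.
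\end{equation}

\section{Analysis of the quantum part}\label{quantum}

\subsection{A commutator estimate}

\begin{lem}\label{comm}
If $F$ is smooth and bounded with all its derivatives, and $u\in H^\infty$, then
$$\hbar^{-1}\big\|[\jb p^a,F]u\big\|\les\|\nabla F\|_{C^b}\|\jb p^{a-1}u\|.$$
\end{lem}

\begin{proof}
Since $0<a<2$, there is $c_a>0$ such that
$$\jb\xi^a=c_a\int_0^\infty\big(1-e^{-\tau}e^{-\tau|\xi|^2}\big)\frac{d\tau}{\tau^{1+a/2}}.$$
Let $\phi_\tau(z)=(4\pi\tau)^{-3/2}e^{-|z|^2/4\tau}$. Then
$$[e^{-\tau|p|^2},F]u(q)=\int\phi_\tau(z)\big(F(q+\hbar z)-F(q)\big)u(q+\hbar z)\,dz.$$
The difference in parentheses equals $\hbar z\cdot\nabla F(q)+O\big([\nabla F]_b|\hbar z|^{1+b}\big)$. The first term contributes $2i\hbar\tau\nabla F\cdot p\,e^{-\tau|p|^2}u$. By Young's inequality, the second contributes a function of norm $O\big([\nabla F]_b\hbar^{1+b}\tau^{(1+b)/2}\|u\|\big)$. We integrate these in $\tau$. The remainder is integrable against $e^{-\tau}\tau^{-1-a/2}$ because $1+b>a$. The main term is computed by differentiating the formula for $\jb\xi^a$. The result is
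$$\hbar^{-1}[\jb p^a,F]u=-ia\nabla F\cdot p\jb p^{a-2}u+O_{L^2}\big(\hbar^b[\nabla F]_b\|u\|\big),$$
which implies the claim.
\end{proof}

\subsection{Propagation of weights}

In this subsection $U\in C([1,T];L^\infty)$ is any real potential, and $\cU$ is the propagator in \eqref{lensH}. Define
$$\theta(t)=\int_1^t\eta_{r(\tau)}*U(\tau)\,\frac{d\tau}\tau,\qquad r(\tau)=\tau^{-1/4}.$$
For $w=e^{i\theta/\hbar}\cU u$, a direct computation gives
\begin{equation}\label{gauge}
i\hbar\p_tw=Hw,\qquad H=\frac{|p-G|^2}{2t^2}+\mathcal R,\qquad G=\nabla\theta,\quad\mathcal R=\frac{U-\eta_{r(t)}*U}t.
\end{equation}

\begin{prop}\label{linear}
If $\|U(t)\|_{C^{1,\beta}}\leq B$ on $[1,T]$, then on this interval
\begin{equation}\label{weighted}
\big\|\jb p^ae^{i\theta(t)/\hbar}\cU(t)u\big\|\leq e^{C(B+B^2)}\|\jb p^au\|,\qquad\|p\,\cU(t)u\|\leq\|pu\|+B\ln(t)\|u\|.
\end{equation}
Consequently, there is $R(A,B)=CAe^{C(B+B^2)}$ such that, if $\|\gamma_1\|_{\cX}\leq A$, the operator $\Gamma(t)=\cU(t)\Gamma(1)\cU(t)^*$ satisfies
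\begin{equation}\label{mbound}
\|m(t)\|_{L^\infty}\leq R(A,B),\qquad(M\mathcal K(t))^{1/2}\les A(1+B\ln t).
\end{equation}
\end{prop}

\begin{proof}
Mollifying $U$ in $q$ preserves the hypothesis, and the resulting phases and propagators converge strongly on $L^2$. By lower semicontinuity, we may therefore assume that $U$ is smooth in $q$ and that $u\in H^\infty$. The second estimate in \eqref{weighted} follows from $\hbar^{-1}[p,U]=-i\nabla U$.

For the first, the definition of $\theta$ gives
\begin{equation}\label{Gbounds}
\|G\|_{L^\infty}\les B\ln t,\qquad\|\nabla^\ell G\|_{L^\infty}\les Bt^{\ell/4}\quad(1\leq\ell\leq3),\qquad\|\mathcal R\|_{C^{1,b}}\les Bt^{-1-(\beta-b)/4}.
\end{equation}
Expand $|p-G|^2=|p|^2-2G\cdot p+i\hbar\dv G+|G|^2$. The first term commutes with $\jb p^a$. For the second we have $[\jb p^a,G\cdot p]=[\jb p^a,G]\cdot p$, and $\|\jb p^{a-1}pw\|\leq\|\jb p^aw\|$. By \eqref{Gbounds},
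$$\|\nabla G\|_{C^1}+\|\nabla\dv G\|_{C^1}+\|\nabla|G|^2\|_{C^1}\les(B+B^2)t^{3/4}.$$
Since $H$ is symmetric, Lemma \ref{comm} yields
$$\frac d{dt}\|\jb p^aw\|\leq\hbar^{-1}\big\|[\jb p^a,H]w\big\|\les(B+B^2)\big(t^{-5/4}+t^{-1-(\beta-b)/4}\big)\|\jb p^aw\|.$$
The coefficient is integrable on $[1,\infty)$, so Gronwall's inequality proves \eqref{weighted}.

Now let $\widetilde\Gamma=e^{i\theta/\hbar}\Gamma(t)e^{-i\theta/\hbar}$. By \eqref{weighted} and Lemma \ref{weights}(ii), $\|\jb p^a\widetilde\Gamma\jb p^a\|\les Ae^{C(B+B^2)}$. The operators $\widetilde\Gamma$ and $\Gamma(t)$ have the same density, so Lemma \ref{weights}(i) bounds $m$. The bound on $\mathcal K$ follows by applying the second estimate in \eqref{weighted} to each eigenfunction of $\Gamma(1)$.
\end{proof}

\subsection{Decay estimates}

It is convenient to solve a truncated problem first.

\begin{lem}\label{trunc}
Let $R>0$ and $\|\gamma_1\|_{\cX}<\infty$. There is a unique $m\in C([1,\infty);L^1\cap L^2)$ which is the density of the operator \eqref{lensH} with $U=V*\min(m,R)$. The potential $U$ is continuous in time with values in $C^{1,\beta}$. Moreover, solutions of \eqref{H} with datum $\gamma_1$ are unique.
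\end{lem}

\begin{proof}
Consider nonnegative $\sigma\in C([1,T];L^1\cap L^2)$ with $\int\sigma\leq M$. Let $\Psi(\sigma)$ be the density of \eqref{lensH} with $U=V*\min(\sigma,R)$. By \eqref{pot}, $U$ is continuous in $C^{1,\beta}$ with norm $O(M+R)$. By Proposition \ref{linear}, $\Psi(\sigma)$ is bounded in $L^\infty$ independently of $\sigma$. It has mass $M$ and is continuous in $L^1$, hence also in $L^2$.

Given $\sigma$ and $\sigma'$, let $w_j,w_j'$ be the corresponding evolutions of the eigenfunctions of $\Gamma(1)$, and put $d=h^3\sum\nu_j|w_j-w_j'|^2$. Duhamel's formula and Cauchy-Schwarz give
$$\|d(t)\|_{L^1}^{1/2}\leq\frac{M^{1/2}}\hbar\int_1^t\|U-U'\|_{L^\infty}d\tau,\qquad|\Psi(\sigma)-\Psi(\sigma')|\leq d^{1/2}\big(\Psi(\sigma)^{1/2}+\Psi(\sigma')^{1/2}\big).$$
Together with \eqref{pot}, this shows that
$$\|(\Psi(\sigma)-\Psi(\sigma'))(t)\|_{L^1\cap L^2}\leq C_{\hbar,R,\gamma_1}\int_1^t\|\sigma-\sigma'\|_{L^1\cap L^2}\,d\tau.$$
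Picard iteration gives a unique fixed point on every interval $[1,T]$. Any two solutions of \eqref{H} on $[1,T]$ solve the same truncated problem when $R$ is large, so they agree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{decay}]
Take $R=1$ in Lemma \ref{trunc}, and assume $\eps\leq1$. Then $\|U\|_{C^{1,\beta}}$ is bounded by a constant depending only on $\beta$, and \eqref{mbound} gives $m\leq C\eps$. If $C\eps_0\leq1$, the truncation is never active, and we have a global solution of \eqref{H}. Finally, \eqref{pot} gives $\|\nabla U\|_{L^\infty}\les\eps$.
\end{proof}

\section{Analysis of the classical part}\label{classical}

In this section $f$ is as in Theorem \ref{limit}, and constants may depend on $f$. The characteristics of \eqref{lensVP} solve
$$\dot Q=t^{-2}\Xi,\qquad\dot\Xi=-t^{-1}\nabla U(t,Q),\qquad(Q,\Xi)(1)=(q,\xi).$$

\subsection{Asymptotic potential}

By \eqref{D}, $\nabla U$ is bounded, so $|\Xi(t)-\xi|\les\ln t$. In view of \eqref{g1},
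\begin{equation}\label{clog}
\|m(t)\|_{L^\infty}\les(1+\ln t)^3,\qquad\iint|\xi|g(t)\les1+\ln t.
\end{equation}
Lemma \ref{cauchy}, applied with $j=\int\xi g\,d\xi$, shows that there is $U_\infty\in C^{1,\beta}$ with
\begin{equation}\label{clU}
\|U(t)-U_\infty\|_{C^{1,\beta}}\les t^{-c}.
\end{equation}
We use this $U_\infty$ to define $\mathcal M_t$, and identify it at the end of the section. Then
$$f^\sharp(t)=g(1)\circ\cA_t^{-1},\qquad\cA_t(q,\xi):=\big(Q(t),\ \Xi(t)+\ln(t)\nabla U_\infty(Q(t))\big).$$
Each $\cA_t$ is a measure-preserving homeomorphism, being the flow followed by a shear.

\subsection{Asymptotic characteristics}

\begin{prop}\label{flow}
As $t\to\infty$, $\cA_t$ converges locally uniformly to a measure-preserving homeomorphism $\cA_\infty$ of $\R^6$.
\end{prop}

\begin{proof}
\textbf{a. Convergence.} For bounded $\xi$, the position $Q(t)$ has a limit $Q_\infty$, and $|Q(t)-Q_\infty|\les(1+\ln t)/t$. We freeze the correction at $Q_\infty$. By \eqref{clU},
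$$\frac d{dt}\big(\Xi+\ln(t)\nabla U_\infty(Q_\infty)\big)=t^{-1}\big(\nabla U_\infty(Q_\infty)-\nabla U(t,Q)\big)=O(t^{-1-c}).$$
Also $\ln(t)|\nabla U_\infty(Q)-\nabla U_\infty(Q_\infty)|\to0$, because $\nabla U_\infty\in C^\beta$. Hence $\cA_t$ has a locally uniform limit $\cA_\infty$, which is continuous.

\medskip
\textbf{b. Bounds for the inverses.} Fix $t$ and a characteristic. This time we freeze the correction at $Q(t)$. Put
$$Z(\tau)=\Xi(\tau)+\ln(\tau)\nabla U_\infty(Q(t)),\qquad\bar Z=\sup_{1\leq\tau\leq t}|Z(\tau)|.$$
For $\tau\leq t$ we have $|Q(\tau)-Q(t)|\les(1+\bar Z+\ln\tau)/\tau$. Therefore $|\dot Z(\tau)|\les\tau^{-1-c}(1+\bar Z)^\beta$, and
$$\bar Z\leq|Z(t)|+C(1+\bar Z)^\beta.$$
Since $\beta<1$, this bounds $\bar Z$ in terms of $|Z(t)|$. Now $\cA_t(q,\xi)=(Q(t),Z(t))$, $\xi=Z(1)$, and $|q-Q(t)|\les1+\bar Z$. Thus $\cA_t^{-1}$ is bounded on bounded sets, uniformly in $t$.

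\medskip
\textbf{c. Injectivity.} Suppose two characteristics have the same image under $\cA_\infty$. Their limits $Q_\infty$ agree, so by step a the difference of their momenta tends to zero. Let $d(t)=\sup_{\tau\geq t}|\Xi_1(\tau)-\Xi_2(\tau)|$. Integrating from infinity gives $|Q_1(t)-Q_2(t)|\leq d(t)/t$. We have $\omega(d/\tau)\leq\tau^{-1}(1+\ln\tau)\omega(d)$, so \eqref{loglip} and \eqref{clog} yield
$$d(t)\les\int_t^\infty\tau^{-2}(1+\ln\tau)^4\,\omega(d(\tau))\,d\tau.$$
The weight is integrable and $\int_0^1dr/\omega(r)=\infty$. Osgood's lemma gives $d\equiv0$, so the characteristics coincide.

\medskip
\textbf{d. Conclusion.} For $z\in\R^6$, step b shows that $\cA_t^{-1}z$ has a limit point as $t\to\infty$. By step a, $\cA_\infty$ maps this point to $z$. Hence $\cA_\infty$ is a continuous bijection. It is proper by step b, so it is a homeomorphism. If $\varphi\in C_c(\R^6)$, the functions $\varphi\circ\cA_t$ are supported in a fixed compact set and converge uniformly. Thus $\int\varphi\circ\cA_\infty=\int\varphi$.
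\end{proof}

\begin{proof}[Proof of Theorem \ref{limit}(i)]
Put $f_\infty=g(1)\circ\cA_\infty^{-1}$. For $\varphi\in C_c$, the quantity $\jb{f^\sharp(t),\varphi}=\jb{g(1),\varphi\circ\cA_t}$ is continuous on $[1,\infty]$, while $\|f^\sharp(t)\|_{L^2}=\|f_1\|_{L^2}$ on this interval. Therefore
\begin{equation}\label{fcont}
f^\sharp\in C([1,\infty];L^2).
\end{equation}
These functions are nonnegative and have the same integral, so the convergence also holds in $L^1$. In particular, $m(t)=\int f^\sharp(t)d\xi\to\int f_\infty d\xi$ in $L^1$, which identifies $U_\infty$.
\end{proof}

\section{Asymptotic behavior}\label{asymp}

\subsection{The quantum profile}

\begin{proof}[Proof of Theorem \ref{modscat}]
By \eqref{pot}, $\|U\|_{C^{1,\beta}}\les A$. Proposition \ref{linear}, together with \eqref{kbounds} and \eqref{keq}, allows us to apply Lemma \ref{cauchy}. We obtain $U_\infty$ with
\begin{equation}\label{qU}
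\|U(t)-U_\infty\|_{C^{1,\beta}}\les_At^{-c},
\end{equation}
which contains \eqref{Erate}. With this potential, $\gamma^\sharp(t)=e^{i\ln(t)U_\infty/\hbar}\Gamma(t)e^{-i\ln(t)U_\infty/\hbar}$.

\medskip
\textbf{a. Strong convergence.} In this step constants may depend on $\hbar$ and $A$. For $u\in H^a$, the function $w=e^{i\theta/\hbar}\cU u$ is bounded in $H^a$ by \eqref{weighted}. By \eqref{gauge} and \eqref{Gbounds},
$$\|\p_tw\|_{H^{-1}}\les t^{-2}(1+\ln t)^2+t^{-1-c}.$$
Hence $w$ converges in $H^{-1}$, and so in $L^2$ by interpolation. Moreover,
$$\theta(t)-\ln(t)U_\infty=\int_1^t\big(\eta_{r(\tau)}*U(\tau)-U_\infty\big)\frac{d\tau}\tau$$
converges uniformly by \eqref{qU}. It follows that the unitary operators $e^{i\ln(t)U_\infty/\hbar}\cU(t)$ converge strongly, first on $H^a$ and then on $L^2$, to an isometry $\Omega$.

Set $\gamma_\infty=\Omega\Gamma(1)\Omega^*$. It has the same nonzero eigenvalues as $\gamma_1$. Applying dominated convergence to the spectral decomposition of $\Gamma(1)$, we get $\gamma^\sharp(t)\to\gamma_\infty$ in trace norm. The density of $\gamma^\sharp(t)$ is $m(t)$, so $m(t)\to m_\infty$ in $L^1$ and $U_\infty=V*m_\infty$. This proves (i).

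\medskip
\textbf{b. The uniform rate.} Let $\chi\in C_c^\infty$ correspond to $\varphi\in\mathcal T$. Fix $s\geq1$ and put $\widetilde U=\eta_{r(s)}*U_\infty$. For $s\leq t\leq2s$ define
$$I(t)=\iint e^{i\ln(t)D_\hbar\widetilde U}k(t)\chi\,dq\,dy.$$
If $\widetilde U$ is replaced by $U_\infty$, this becomes $\jb{W[\gamma^\sharp(t)],\varphi}$. By \eqref{kbounds}, the replacement changes $I(t)$ by $O(s^{-\beta/4}(1+\ln s))$. Equation \eqref{keq} gives
$$\dot I=-\frac i{t^2}\iint\nabla_yk\cdot\nabla_q\big(e^{i\ln(t)D_\hbar\widetilde U}\chi\big)+\frac it\iint D_\hbar(\widetilde U-U)\,e^{i\ln(t)D_\hbar\widetilde U}k\chi.$$
On the support of $\chi$ we have $|\nabla_qD_\hbar\widetilde U|\les s^{1/4}$ and $|D_\hbar(\widetilde U-U)|\les s^{-c}$. Using \eqref{kbounds} and \eqref{mbound}, we find
$$|\dot I|\les s^{-7/4}(1+\ln s)^2+s^{-1-c}.$$
Thus $\jb{W[\gamma^\sharp(t)],\varphi}$ varies by $O(s^{-c})$ on $[s,2s]$, uniformly in $\hbar$. Summing over dyadic intervals proves \eqref{weakrate}.
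\end{proof}

\subsection{The limit on bounded time intervals}

Let $\hbar_n$, $\gamma_1^n$ and $f_1$ be as in Theorem \ref{limit}, and let $A=\sup_n\|\gamma_1^n\|_{\cX}$. The next proposition does not use \eqref{D}. The identification of the limit follows \cite{LPaul}. The additional point is that the quantum densities remain bounded.

\begin{prop}\label{bounded}
Let $f$ solve \eqref{VP} on $[1,T]$ with datum $f_1$, and let $B\geq1+\sup_{[1,T]}\|U\|_{C^{1,\beta}}$. Let $\Gamma^n$, $m^n$, $U^n$ be given by Lemma \ref{trunc} with $R=R(A,B)$. For large $n$ we have $\|U^n\|_{C^{1,\beta}}\leq B$ and $m^n\leq R$ on $[1,T]$, so the truncation is inactive there. Moreover, uniformly on $[1,T]$,
$$U^n(t)\to U(t)\ \text{ in }C^{1,\beta},\qquad W[\Gamma^n(t)]\wkly g(t)\ \text{ in }L^2,\qquad m^n(t)\wkly m(t).$$
\end{prop}

\begin{proof}
It suffices to find, in any subsequence, a further subsequence with these properties. Let $T_n\leq T$ be the largest time such that $\|U^n\|_{C^{1,\beta}}\leq B$ on $[1,T_n]$, with $T_n=1$ if there is none. We may assume $T_n\to T_*$. On $[1,T_n]$ the bounds \eqref{mbound} hold; at $t=1$ they follow from Lemma \ref{weights}. So $m^n\leq R$ and $U^n=V*m^n$ there. In this proof, we extend all these functions from $[1,T_n]$ to $[1,T]$ as constants in time.

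\medskip
\textbf{a. Compactness.} By \eqref{kbounds} and \eqref{keq}, $W[\Gamma^n]$ is bounded in $L^2$, and $\jb{W[\Gamma^n(t)],\varphi}$ is Lipschitz in $t$, uniformly in $n$, for each $\varphi\in\mathcal T$. Along a subsequence, $W[\Gamma^n(t)]\wkly\tilde g(t)$ uniformly in $t$, where $\tilde g\geq0$ is bounded in $L^1\cap L^\infty$. Put $\tilde m=\int\tilde g\,d\xi$.

By \eqref{kbounds} and \eqref{mbound}, $\|k^n(\cdot,y)-m^n\|_{L^1}\les|y|$. Hence, for $\psi\in C_c^\infty(\R^3)$,
$$\int\psi m^n=\iint\psi(q)\eta_r(y)k^n\,dq\,dy+O(r)=\iint\psi(q)\hat\eta(r\xi)W[\Gamma^n]\,dq\,d\xi+O(r),$$
where $\hat\eta(\xi)=\int\eta_1(y)e^{i\xi\cdot y}dy$. Letting $n\to\infty$ and then $r\to0$, we get $m^n(t)\wkly\tilde m(t)$, uniformly in $t$ by the continuity equation. In particular, $\tilde m\leq R$.

The continuity equation and the second moment at $t=1$ also give $\int_{|q|>L}m^n(t)\les L^{-1}$ for $L\geq1$. With the bound $m^n\leq R$, this shows that $U^n(t)$ converges pointwise to $\widetilde U(t):=V*\tilde m(t)$, and tends to zero at infinity uniformly in $n$. By \eqref{pot}, $U^n(t)$ is bounded in $C^{1,\beta'}$ for some $\beta'>\beta$. The convergence is therefore uniform in $q$, and by interpolation it holds in $C^{1,\beta}$. Lemma \ref{cauchy} makes it uniform in $t$.

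\medskip
\textbf{b. Identification.} It follows that $D_{\hbar_n}U^n\to y\cdot\nabla\widetilde U$ locally uniformly. Passing to the limit in \eqref{keq}, we see that $\tilde g$ solves \eqref{lensVP} on $[1,T_*]$, with potential $V*\tilde m$, bounded density, and datum $g(1)$. By (F1), $\tilde g=g$ on $[1,T_*]$. Consequently,
$$\|U^n(T_n)\|_{C^{1,\beta}}\to\|U(T_*)\|_{C^{1,\beta}}\leq B-1.$$
The potential of Lemma \ref{trunc} is continuous in $C^{1,\beta}$. By the maximality of $T_n$, we must have $T_n=T$ for large $n$.
\end{proof}

\subsection{The limit for all times}

\begin{proof}[Proof of Theorem \ref{limit}(ii)]
\textbf{a. Global bounds.} By \eqref{clU}, $B_0:=\sup_{t\geq1}\|U(t)\|_{C^{1,\beta}}$ is finite. Let $B=B_0+1$, and consider the solutions of Lemma \ref{trunc} with $R=R(A,B)$. On any interval $[1,T]$ on which $\|U^n\|_{C^{1,\beta}}\leq B$, Proposition \ref{linear} shows that the truncation is inactive. Lemma \ref{cauchy} then gives
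\begin{equation}\label{tail}
\|U^n(t)-U^n(s)\|_{C^{1,\beta}}\leq C_1s^{-c},\qquad1\leq s\leq t\leq T,
\end{equation}
where $C_1$ depends on $A$ and $B$, but not on $n$ or $T$.

Choose $T_0$ with $C_1T_0^{-c}\leq\frac14$. By Proposition \ref{bounded}, for large $n$ we have $\|U^n\|_{C^{1,\beta}}\leq B_0+\frac14$ on $[1,T_0]$. After $T_0$, as long as this norm is at most $B$, \eqref{tail} shows that it is at most $B_0+\frac12$. By continuity it never reaches $B$. Hence $\gamma^n$ is a global solution of \eqref{H}, with $m^n\leq R$ for all time, and Theorem \ref{modscat} applies uniformly in $n$. Combining Proposition \ref{bounded} on long intervals with \eqref{clU} and \eqref{tail}, we obtain
\begin{equation}\label{Uall}
\sup_{1\leq t\leq\infty}\|U^n(t)-U(t)\|_{C^{1,\beta}}\to0.
\end{equation}
This proves the first part of \eqref{weaklimit}. Note also that $m\leq R$, by weak convergence.

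\medskip
\textbf{b. Weak convergence of the profiles.} We claim that, if $t_n\to t_*$ in $[1,\infty]$, then
\begin{equation}\label{seq}
W[\gamma^{n\sharp}(t_n)]\wkly f^\sharp(t_*)\quad\text{in }L^2.
\end{equation}
The left side is bounded in $L^2$, so it is enough to test against $\varphi\in\mathcal T$.

Suppose $t_*<\infty$. The partial Fourier transform of the left side is $e^{i\ln(t_n)D_{\hbar_n}U^n_\infty}k^n(t_n)$. By \eqref{Uall}, the first factor converges locally uniformly to $e^{i\ln(t_*)y\cdot\nabla U_\infty}$. By Proposition \ref{bounded}, the second converges weakly to $\int g(t_*)e^{i\xi\cdot y}d\xi$. The product of these limits is the partial Fourier transform of $f^\sharp(t_*)$.

Suppose $t_*=\infty$. For fixed $T$, \eqref{weakrate} and the previous case give
$$\limsup_n\big|\jb{W[\gamma^{n\sharp}(t_n)]-f^\sharp(T),\varphi}\big|\les T^{-c}.$$
Letting $T\to\infty$ and using \eqref{fcont} proves \eqref{seq}. Since $[1,\infty]$ is compact, \eqref{seq} and \eqref{fcont} imply the second part of \eqref{weaklimit}.

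\medskip
\textbf{c. Strong convergence.} For every $t\in[1,\infty]$, the operator $\gamma^{n\sharp}(t)$ has the same nonzero eigenvalues as $\gamma_1^n$. If the data converge strongly, then \eqref{kbounds} and Proposition \ref{flow} give
$$\|W[\gamma^{n\sharp}(t_n)]\|_{L^2}=\|W[\gamma^n_1]\|_{L^2}\to\|f_1\|_{L^2}=\|f^\sharp(t_*)\|_{L^2}.$$
So the convergence in \eqref{seq} is strong. The same compactness argument yields \eqref{stronglimit}.
\end{proof}

\subsection{Rate of convergence}

We use the coupling method of \cite{GP,Laf1}. As in \cite{Iac,IL}, positions and momenta are weighted differently. Here the weight also depends on time, which makes the estimate uniform.

\begin{proof}[Proof of Theorem \ref{limit}(iii)]
Let $(Q_z,\Xi_z)$ be the classical characteristic starting from $(x_z,v_z-x_z)$. Let $\cU^n$ be the quantum propagator, and put $\Sigma_z(t)=\cU^n(t)\mathcal L_1^*S(z)^{1/2}$. Using Hilbert-Schmidt norms, define
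$$X(t)^2=h_n^3\int\|(q-Q_z(t))\Sigma_z(t)\|_{HS}^2\,dz,\qquad Y(t)^2=h_n^3\int\|(p-\Xi_z(t))\Sigma_z(t)\|_{HS}^2\,dz.$$
By hypothesis, $X(1)+Y(1)\les\delta$. Let $\pi_t(q,z)$ be the density of the operator $\Sigma_z\Sigma_z^*$. Its marginals are $m^n(t,q)$ and $f_1(z)$, and $X^2=\iint|q-Q_z|^2\pi_t$. Hence
\begin{equation}\label{WX}
t^{-1}d_W(\rho^n(t),\rho(t))=d_W(m^n(t),m(t))\leq X(t).
\end{equation}

The Heisenberg derivatives of $q-Q_z$ and $p-\Xi_z$ are $t^{-2}(p-\Xi_z)$ and $t^{-1}(\nabla U(Q_z)-\nabla U^n(q))$. Duhamel's formula and Minkowski's inequality give
$$X(t)\leq X(1)+\int_1^t\frac{Y(\tau)}{\tau^2}d\tau,\qquad Y(t)\leq Y(1)+\int_1^t\Big(\iint|\nabla U^n(q)-\nabla U(Q_z)|^2\pi_\tau\Big)^{1/2}\frac{d\tau}\tau.$$
Let $L=\ln(1/\delta)\geq1$, so that $\omega(r)\les L(r+\delta)$. Since $m^n\leq R$, \eqref{loglip} gives
$$|\nabla U^n(q)-\nabla U^n(Q_z)|\les L(|q-Q_z|+\delta).$$
Since also $m\leq R$, (F3) and \eqref{WX} give
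$$\iint|\nabla U^n(Q_z)-\nabla U(Q_z)|^2\pi_\tau=\int|\nabla U^n-\nabla U|^2m\les X(\tau)^2.$$
Therefore $Y(t)\les\delta+L\int_1^t(X+\delta)\,d\tau/\tau$. It follows that $Z=\sqrt L(X+\delta)+t^{-1/2}Y$ satisfies
$$Z(t)\les\sqrt L\,\delta+\sqrt L\int_1^t\tau^{-3/2}Z(\tau)\,d\tau.$$
Gronwall's inequality gives $X(t)\les\delta e^{C\sqrt L}$ for all $t\geq1$. By \eqref{WX}, this is \eqref{rate}.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cases}]
In case (a), Theorem \ref{decay} bounds $m^n$ and $U^n$ uniformly for all times. The compactness argument in Proposition \ref{bounded}, with $T_n=T$, produces a solution of \eqref{VP} on each $[1,T]$ with $m\les\eps_0$. By (F1) these form a global solution, and \eqref{pot} gives \eqref{D}.

Case (b) rests on a classical argument for symmetric plasmas \cite{Horst}, which we recall because $f_1$ is only bounded. By (F2) there is a global solution, and by (F1) it is spherically symmetric. Thus
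$$E(t,x)=\frac{M(t,|x|)}{4\pi|x|^3}\,x,\qquad M(t,r)=\int_{|x|\leq r}\rho(t,x)dx.$$
Each trajectory solves $\ddot X=\kappa(t)X$ for some locally bounded $\kappa\geq0$. Let it start from $(x,v)$, and let $v_\perp$ be the component of $v$ orthogonal to $x$. The coordinate of $X$ in the direction of $v_\perp$ solves the same equation, with initial value $0$ and initial derivative $|v_\perp|$. Hence $|X(t)|\geq(t-1)|v_\perp|$. Since $f_1$ is bounded with compact support and $v_\perp$ ranges over a plane,
$$M(t,r)\leq\iint_{|v_\perp|\leq r/(t-1)}f_1\,dx\,dv\les\frac{r^2}{(t-1)^2}.$$
So $\|E(t)\|_{L^\infty}\les(t-1)^{-2}$. For $t\leq2$ the field is bounded by \eqref{pot}, and \eqref{D} follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{finite}]
If the statement fails for some $A$ and $T$, there are $\hbar_n\to0$ and admissible data $\gamma_1^n$ for which no solution on $[1,T]$ has density bounded by $n$. Along a subsequence, $\lambda$ is fixed and $W[\gamma_1^n]\wkly f_1$ in $L^2$. The limit satisfies \eqref{g1} and has a finite velocity moment of order seven. By (F2), it launches a global solution of \eqref{VP}. Proposition \ref{bounded} then provides solutions of \eqref{H} on $[1,T]$, for all large $n$, with uniformly bounded densities. This is a contradiction.
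\end{proof}

\end{document}
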